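\documentclass[12pt]{amsart}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\zer}{\operatorname{zer}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}

\begin{document}
\title[Quasi-polynomial listing of extreme solutions]{Listing the extreme solutions of a two-sided linear system in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cone of nonnegative solutions of a linear system $Ax=Bx$. Listing its extreme rays is the vertex enumeration problem. We show that if there are at most $N$ variables and at most $N$ extreme rays, then a deterministic algorithm lists all the rays in time $\exp((\log N)^{O(1)})$ times a polynomial in the input size. No assumption is made on the dimension, the degeneracy or the coefficients. The bound $N$ is needed only to know when to stop. The proof shows that any incomplete list of rays is exposed by a quotient of a face which has a description of polylogarithmic length.
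\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivations and general information}

Given rational matrices $A$ and $B$ with $m$ columns, consider the two-sided system
\begin{equation}\label{e:system}
Ax=Bx,\qquad x\geq 0.
\end{equation}
Its solutions form a pointed polyhedral cone, and to find all of them means to list the extreme rays of this cone. After homogenization and the introduction of slack variables, every pointed polyhedron takes this form. Thus the problem includes the enumeration of the vertices of a polytope given by inequalities and, by polarity, the computation of convex hulls.

Our starting point is the work of Gaubert and Sergeev~\cite{GS} on the max-plus eigenproblem $A\otimes x=\lambda\otimes B\otimes x$, which they relate to the Perron--Frobenius theory of ordinary pencils. They determine the values of $\lambda$ for which an eigenvector exists. The next task, in either arithmetic, is to describe all the eigenvectors. Max-plus elimination methods for this task go back to Butkovi\v{c} and Heged\"us~\cite{BH}, see also~\cite{AGG}. Max-plus systems with entries $0$ and $-\infty$ encode finite closure systems, and Babin~\cite{Bab} recently proved that the completeness of a list of generators is coNP-complete in that setting. Here we treat the ordinary arithmetic.

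The number of vertices can be exponential in the input size, so the running time has to be measured against the input and the output together. Polynomial bounds are known in fixed dimension~\cite{Cha}, for simple polytopes~\cite{AF} and for simplicial polytopes~\cite{BFM}. On degenerate polytopes the standard methods may construct far more intermediate objects than there are vertices and facets~\cite{ABS,Bre}. The general question opens the problem list of Kaibel and Pfetsch~\cite{KP}; see~\cite{JZ} for a homological approach. Khachiyan, Boros, Borys, Elbassioni and Gurvich~\cite{KBBEG} proved that generating the vertices of an unbounded polyhedron is NP-hard, when its extreme directions are not counted in the output. For the related problem of hypergraph dualization, Fredman and Khachiyan~\cite{FK} gave a quasi-polynomial algorithm. To our knowledge, no quasi-polynomial bound was known for arbitrary polytopes, even when the number of vertices is given in advance.

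\subsection{Contents of the paper}

We prove that if $m$ and the number of extreme rays of~\eqref{e:system} are at most $N$, then all the extreme rays can be listed deterministically in time
\[
2^{O((\log N)^{408})}\cdot(\text{input size})^{O(1)}
\]
(Theorem~\ref{t:main}). The exponent has not been optimized. If $N$ is not supplied, the algorithm still prints every ray within this time, but it cannot then announce that the list is complete. Thus we do not obtain a quasi-polynomial completeness test for all inputs. Corollary~\ref{c:verif} describes the inputs which remain.

The algorithm keeps a list of known rays. It searches through quotients of faces, which we call minors, for one in which linear programming reveals a missing ray. The work lies in proving that such a minor can be specified by polylogarithmically many indices. The key is Theorem~\ref{t:key}, which excludes a certain sparse configuration of rays and coordinates. If the configuration were present, a valid inequality could be split again and again into more localized ones, until there were not enough coordinates to express it.

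The choice between a frequent element and a successful random construction is in the spirit of~\cite{FK}. The idea of playing the number of vertices against the number of facets comes from Figiel, Lindenstrauss and Milman~\cite{FLM}. We also use sparsification by sampling, as in~\cite{Alt}, and a conditioning argument from Raz~\cite{Raz}. Randomness occurs in the proof only.

Section~\ref{s:minors} introduces minors, Section~\ref{s:refine} proves Theorem~\ref{t:key}, and Section~\ref{s:algo} derives the algorithm.

\subsection{Notation}

Let $E$ be a finite set of \emph{coordinates}, $L\subseteq\R^E$ a subspace and $K=L\cap\R_+^E$. Vectors are compared coordinatewise. The support $\supp U$ of a set of vectors is the union of their supports, and $\R^I$ denotes the vectors supported in $I\subseteq E$.

We write $K^*$ for the cone of linear forms on $L$ which are nonnegative on $K$. For forms, $\varphi\leq\varphi'$ means $\varphi'-\varphi\in K^*$. By Farkas' lemma, each form in $K^*$ is a nonnegative combination of coordinates. When such a combination has been fixed, we also evaluate the form on vectors outside $L$. For polyhedra and linear programming we refer to~\cite{Sch}.

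Throughout, $T=\lceil\log_2N\rceil$. Since $N$ is only an upper bound, we assume that $T$ exceeds a sufficiently large absolute constant.

\section{Lists of rays and their minors}\label{s:minors}

\subsection{Restriction and contraction}

An \emph{instance} is a pair $(K,V)$, where $V$ is a finite ordered list of vectors of $K$. Zero vectors are always discarded from the list. We denote by $Q$ the cone generated by $V$, and by $Q^*$ the cone of forms on $L$ which are nonnegative on $V$. The instance is \emph{complete} if $Q=K$. An extreme ray of $K$ outside $Q$ is \emph{missing}. For an incomplete instance, $\zer(K,V)$ is the largest number of zero coordinates of a missing ray. The instance has \emph{size at most $N$} if $|E|$, $|V|$ and the number of extreme rays of $K$ are at most $N$.

The \emph{restriction} to $I\subseteq E$ is the instance $(K\cap\R^I,V\cap\R^I)$ with coordinate set $I$. The \emph{contraction} of $C\subseteq V$ is obtained by projecting $L$, $K$ and $V$ onto the coordinates outside $\supp C$. It is again an instance: if $w\in L$ has a nonnegative projection, then adding to $w$ a large multiple of $\sum_{v\in C}v$ gives a point of $K$ with the same projection. A \emph{minor} is the result of a sequence of such operations.

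\begin{lemma}\label{l:minor}
Every minor is obtained by restricting to a set $I$ and then projecting out a set $D\subseteq I$. A minor of an instance of size at most $N$ has size at most $N$, and a minor of a complete instance is complete. If a minor is incomplete, its value of $\zer$ does not exceed that of the original instance.
\end{lemma}
\begin{proof}
A further contraction enlarges $D$, and a further restriction to $I'$ replaces $I$ by $I'\cup D$. The cone $Q\cap\R^I$ is generated by $V\cap\R^I$, so the points of $Q\cap\R^I$ project into the cone generated by the list of the minor. Each extreme ray of the minor is the projection of an extreme ray of the face $K\cap\R^I$, hence of $K$. The latter ray is missing if the former is, and it has at least as many zero coordinates.
\end{proof}

\begin{definition}
An instance is \emph{evident} if either $V$ is empty and $K\neq\{0\}$, or there are $v\in V$, $y\in Q^*$ and $d\in L$ with $y(v)=0$, $\supp d\subseteq\supp v$ and $y(d)\neq0$.
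\end{definition}

\begin{lemma}\label{l:evident}
Given a rational instance and a minor of it, one can test in polynomial time whether the minor is evident and, if it is, find a missing ray of the original instance. An incomplete instance with $\zer=0$ is evident.
\end{lemma}
\begin{proof}
The first alternative is a linear program. For the second, let $v$ run through the list and $d$ through a basis of $L\cap\R^{\supp v}$ in the minor, and look for $y$ by linear programming. For small $\epsilon>0$ both $v\pm\epsilon d$ are nonnegative, and $y$ is negative on one of them. In either case we obtain a point of the minor which its list does not generate. A preimage of this point in $K\cap\R^I$ lies outside $Q$. Decompose it into extreme rays of $K$; one of these is missing.

If $\zer=0$, an extreme ray has full support. Then $K$ is this ray, and since the ray is missing, $V$ is empty.
\end{proof}

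\subsection{Essential vectors and essential coordinates}

\begin{definition}
A vector $u\in V$ is \emph{essential} if every $y\in Q^*$ with $y(u)=0$ belongs to $K^*$. A coordinate $j$ is \emph{essential} if every $w\in K$ with $w_j=0$ belongs to $Q$.
\end{definition}

\begin{lemma}\label{l:essential}
Let $u\in V$.
\begin{itemize}
\item[1.] If $u$ is essential, it remains so in every restriction which contains it.
\item[2.] If $(K,V)$ is not evident and the contraction of $u$ is complete, then $u$ is essential.
\end{itemize}
\end{lemma}
\begin{proof}
1: Let $y$ be nonnegative on $V\cap\R^I$ and vanish at $u\in\R^I$. Extend it to $L$ and add a large multiple of the sum of the coordinates outside $I$. The result lies in $Q^*$ and vanishes at $u$, so it lies in $K^*$. It agrees with $y$ on $K\cap\R^I$.

2: Let $y\in Q^*$ and $y(u)=0$. As the instance is not evident, $y$ vanishes on $L\cap\R^{\supp u}$, and so it factors through the projection. The projected instance is complete, whence $y\in K^*$.
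\end{proof}

\subsection{Probabilistic estimates}

Let $S$ be a sum of $k$ independent random variables with values in $[0,b]$. We use the Hoeffding and Chernoff bounds~\cite{DP}:
\begin{align}
\Prob\bigl(S\leq\E S-k\epsilon\bigr)&\leq\exp(-2k\epsilon^2/b^2),\label{e:hoeff}\\
\Prob\bigl(S\geq(1+\epsilon)M\bigr)&\leq\exp(-\epsilon^2M/(3b))\qquad(\E S\leq M,\ 0<\epsilon\leq1).\label{e:chern}
\end{align}
The following fact is also standard, see~\cite{Raz}.

\begin{lemma}\label{l:cond}
Suppose that, at some stage of a finite random process, $k$ independent samples are drawn from a distribution $p$ determined by the past. Let $\mathcal E$ be an event of probability at least $\exp(-2T)$. Let $p'$ be the average of the laws of these $k$ samples, conditioned on the past and on $\mathcal E$. Then
\[
\E\Bigl[\sum_h(p_h-p'_h)^+\Bigm|\mathcal E\Bigr]\leq\sqrt{T/k}.
\]
\end{lemma}
\begin{proof}
The relative entropy of $\Prob(\cdot\mid\mathcal E)$ with respect to $\Prob$ is at most $2T$. By the chain rule, the expected contribution of the $k$ samples is at most $2T$. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals, and it is convex. Hence the expected relative entropy of $p'$ with respect to $p$ is at most $2T/k$. Apply the inequalities of Pinsker and Jensen.
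\end{proof}

\section{The refinement method}\label{s:refine}

\subsection{A forbidden configuration}

\begin{theorem}\label{t:key}
Let $(K,V)$ be an incomplete instance of size at most $N$, and let $G=T^{400}$. Then there are no essential vectors $u_1,\dots,u_G$ and essential coordinates $j_1,\dots,j_G$, repetitions being allowed, such that
\begin{itemize}
\item[(i)] every $u_i$ vanishes on all of $j_1,\dots,j_G$;
\item[(ii)] every coordinate is positive on at most $T$ of $u_1,\dots,u_G$;
\item[(iii)] every $v\in V$ is positive on at most $T$ of $j_1,\dots,j_G$.
\end{itemize}
\end{theorem}

\begin{example}
The mechanism can be seen in the cone of pairs $(\sigma,t)\in\R^{G\times G}\times\R$ with $\sigma\geq0$ and $t+\sum_i\sigma_{ij}\geq0$ for all $j$. Let $b_{ij}=(e_{ij},0)$, $u_i=(\sum_je_{ij},-1)$ and $x=(0,1)$, where $e_{ij}$ are the matrix units. The extreme ray $x$ satisfies $G$ relations $x+u_i=\sum_jb_{ij}$. Mixing these relations produces $G^G$ extreme rays $\sum_jb_{i(j)j}-x$. A cone with few extreme rays needs further inequalities to cut such mixtures off. In the proof we find these inequalities and repeat the mixing with them.
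\end{example}

In the rest of this section we assume that the configuration exists and derive a contradiction. The parameters are
\begin{gather*}
\eta=T^{-3},\quad s=T^{-4},\quad\delta=T^{-20},\quad q=T^4,\quad r=T^{12},\quad n=T^{26},\\
\Lambda=T^{39},\quad R=T^{120},\quad\Lambda'=T^{161},\quad\ell=T^{364}.
\end{gather*}
We replace $L$ by the span of $K$ and delete the coordinates which vanish on $K$. If a form $y$ vanishes on $V$, then $\pm y\in K^*$ because $u_1$ is essential, so $y=0$. Hence $Q$ has interior points and $Q^*$ is pointed.

\subsection{An extremal pair}

For $w\in K$ and $y'\in Q^*$, let $g(w)$ and $g^*(y')$ be the geometric means of the numbers $w_{j_i}$ and of the numbers $y'(u_i)$. If $y'(w)<0$, then both are positive, by the definition of essential coordinates and vectors. Among the finitely many pairs of extreme rays of $K$ and $Q^*$ with $y'(w)<0$, choose a pair $(x_0,y)$ maximizing $-y'(w)/(g(w)g^*(y'))$.

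Normalize so that $y(x_0)=-1$, replace each $u_i$ by the multiple with $y(u_i)=1$, and replace $w_{j_i}$ by $F_i(w)=w_{j_i}/(x_0)_{j_i}$ in the definition of $g$. The maximum is then $1$. Since geometric means are superadditive, decomposition into extreme rays gives
\begin{equation}\label{e:gm}
-y'(w)\leq g(w)\,g^*(y')\qquad\text{for all }w\in K,\ y'\in Q^*.
\end{equation}
Let $X$ be the set of extreme rays of $K$ on which $y$ is negative, each represented by its point with $y=-1$. Put $\varphi_0=\frac1G\sum_iF_i$. By~\eqref{e:gm},
\begin{equation}\label{e:phi0}
y+\varphi_0\in K^*,\qquad\varphi_0\geq g\geq1\ \text{ on }X,\qquad\varphi_0(x_0)=1.
\end{equation}
Take an interior point $o$ of $Q$ with $y(o)\leq1$ and $\varphi_0(o)\leq1$, and put $\bar u=o+\frac1G\sum_iu_i$. All coordinates of $\bar u$ are positive, $y(\bar u)\leq2$, and $\varphi_0(\bar u)\leq1$ by (i). We write $w^+=w+s\bar u$.

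\begin{lemma}\label{l:remove}
Let $w\in K$ with $\varphi_0(w)\leq2$, and let $Z\subseteq E$ with $|Z|\leq T^{391}$. There is $d\in Q$ such that $w\leq d\leq w+3\bar u$ and $d_h\leq w_h+\delta\bar u_h$ for all $h\in Z$.
\end{lemma}
\begin{proof}
By (ii), the support of $u_i$ meets $Z$ for at most $T^{392}$ indices $i$. Put $\lambda_i=\delta$ for these indices and $\lambda_i=3$ for the others. The geometric mean of the $\lambda_i$ is at least $3(\delta/3)^{T^{-8}}\geq2$. For $y'\in Q^*$, \eqref{e:gm} and the inequality of the means give
\[
-y'(w)\leq2g^*(y')\leq\frac1G\sum_i\lambda_iy'(u_i).
\]
Hence $d=w+\frac1G\sum_i\lambda_iu_i$ belongs to $Q$.
\end{proof}

\subsection{A well exposed missing ray}

We next move from $x_0$ to a ray $x$ with the following property. If a form is at least $1$ on $X$, and we remove from it a part which is small near $x$, then the loss on the whole of $X$ is controlled by a single form $\zeta$ vanishing at $x$.

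\begin{lemma}\label{l:expose}
There are $x\in X$ and $\zeta\in K^*$ with $\varphi_0(x)\leq1+s$, $\zeta(x)=0$ and $\zeta(\bar u)\leq2T^{13}$, such that the following holds. If $\omega,\Delta\in K^*$, $\omega+\Delta\geq1$ on $X$ and $\omega(x^+)=1$, then
\begin{equation}\label{e:expose}
\omega(w)\geq1-2s-2\Delta(x^+)-\zeta(w)\qquad\text{for all }w\in X.
\end{equation}
\end{lemma}
\begin{proof}
Let $\kappa=s/T$. For $w\in X$ and $\psi\in K^*$ define
\[
J(w,\psi)=\varphi_0(w)+(1+s)\psi(w^+)+\kappa\ln\sum_{w'\in X}\exp(-\psi(w')/\kappa).
\]
Keeping only the term $w'=w$ shows that $J(w,\psi)\geq\varphi_0(w)+s\psi(w^+)$. As $w^+$ is interior to $K$, the function $J$ attains its minimum at some $(x,\psi)$. This minimum is at most $J(x_0,0)\leq1+s$. By~\eqref{e:phi0} we get $\varphi_0(x)\leq1+s$ and $\psi(x^+)\leq1$, so that $\psi(\bar u)\leq1/s$. Put
\[
\zeta=\frac{\varphi_0+(1+s)\psi+c_0y}{s\kappa},\qquad c_0=\varphi_0(x)+(1+s)\psi(x)\leq3.
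\]
For $w\in X$ we have $s\kappa\,\zeta(w)=J(w,\psi)-J(x,\psi)\geq0$. On the other extreme rays $y\geq0$. Thus $\zeta\in K^*$, $\zeta(x)=0$, and $\zeta(\bar u)\leq T^9(7+(1+s)/s)\leq2T^{13}$.

Let $\gamma$ be the probability distribution on $X$ proportional to $\exp(-\psi/\kappa)$. For any $\omega\in K^*$ and $w\in X$, the inequality $J(w,\psi+s\kappa\omega)\geq J(x,\psi)$ yields
\[
\zeta(w)+(1+s)\omega(w^+)\geq-\frac1s\ln\E_\gamma\exp(-s\omega)\geq\Bigl(1-\frac s2\Bigr)\E_\gamma\min(\omega,1).
\]
Here we used $\exp(-t)\leq1-(1-s/2)t$ for $0\leq t\leq s$. Add to this the same inequality written for $\Delta$ and $x$. Since $\min(\omega,1)+\min(\Delta,1)\geq1$ on $X$, we obtain
\[
\zeta(w)+\omega(w^+)+\Delta(x^+)\geq\frac{1-s/2}{1+s}\geq1-2s.
\]
Finally $\omega(w^+)-\omega(w)=\omega(x^+)-\omega(x)\leq\Delta(x)\leq\Delta(x^+)$.
\end{proof}

Fix these $x$ and $\zeta$, and define
\[
z=x+3\bar u,\qquad\rho=(1-\eta)y+\zeta.
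\]
The form $\rho$ is nonnegative on $V$, and $\rho(x)=-(1-\eta)$. Let $\Gamma$ be $(1-\eta)(y+\varphi_0)+\zeta$ plus a sufficiently small positive multiple of the sum of all coordinates. Then
\begin{equation}\label{e:Gamma}
\Gamma\in K^*,\qquad\Gamma\geq\rho,\qquad\Gamma>0\text{ on }V,\qquad\Gamma(x^+)\leq\Gamma(z)\leq T^{14}.
\end{equation}
For $Z\subseteq E$, let $z^Z\in\R^E$ have coordinates $x_h+\delta\bar u_h$ for $h\in Z$ and $z_h$ for $h\notin Z$. This vector decreases as $Z$ grows.

\subsection{The refinement step}

For $h\in E$ let $\hat h(w)=w_h/x^+_h$. For a nonnegative vector $p$ indexed by $E$, let $\varphi_p=\sum_hp_h\hat h$. Every form in $K^*$ can be written in this way, and $\varphi_p(x^+)=\sum_hp_h$.

\begin{definition}
Let $e$ be a nonnegative combination of coordinates, positive on $V$. A probability distribution $p$ on $E$ is \emph{$e$-fine} if
\[
\sum_hp_h\min\bigl(\hat h(v),\Lambda e(v)\bigr)\leq e(v)\qquad\text{for all }v\in V.
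\]
\end{definition}

In other words, up to the error $e(v)$, the value $\varphi_p(v)$ comes from a set of coordinates of probability at most $1/\Lambda$. A sample of far fewer than $\Lambda$ coordinates loses this property. The next lemma restores it while hardly changing the form.

\begin{lemma}\label{l:refine}
Let $e$ be a nonnegative combination of coordinates and $Z\subseteq E$. Let $\varphi_1,\dots,\varphi_n\in K^*$ satisfy $\varphi_j(x^+)=1$, and let $\bar\varphi$ be their average. Assume that
\begin{itemize}
\item[(a)] $\rho+\varphi_j\in K^*$ for all $j$;
\item[(b)] for each $v\in V$ there is a set $J(v)$ of at most $q$ indices such that
\[
\frac1n\sum_{j\notin J(v)}\varphi_j(v)\leq(1+1/T)\,e(v).
\]
\end{itemize}
Then there are $e'$, an $e'$-fine distribution $p'$, and $Z'\supseteq Z$ with $|Z'|\leq|Z|+n\ell$, such that
\begin{gather}
(1-T^{-5})\bar\varphi\leq\varphi_{p'}\leq(1+2\delta)\bar\varphi+2\delta\Gamma,\label{e:close}\\
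e'(z^{Z'})\leq(1+2/T)\,e(z^Z)+7\eta.\label{e:cost}
\end{gather}
\end{lemma}
\begin{proof}
Put $\xi_j=\rho+\varphi_j$ and $c=\Gamma+2\bar\varphi$. Since $z\leq(3/s)x^+$, we have
\[
\xi_j(x)\leq\eta,\qquad0<\xi_j(z)\leq2T^{14},\qquad c(z)\leq2T^{14},\qquad\frac1n\sum_j\xi_j\leq c.
\]
By (a), we can write $\xi_j(w)=\sum_h\beta_{jh}w_h$ with $\beta_{jh}\geq0$. Let $m_j$ be the distribution on $E$ with weights $\beta_{jh}z_h/\xi_j(z)$. For $v\in V$ define
\[
P_j(v)=\{h\colon v_h/z_h>\Lambda'\xi_j(v)/\xi_j(z)\}.
\]
Markov's inequality gives $m_j(P_j(v))\leq1/\Lambda'$.

\emph{Step 1: the terms outside $P_j(v)$.} Draw $\ell$ independent coordinates from $m_j$, and let $\psi_j(w)$ be the average of $\xi_j(z)w_h/z_h$ over them. Then $\psi_j(z)=\xi_j(z)$, and $\psi_j(x)\leq2\eta$ with probability at least $1/2$. For a fixed $v$, the terms with $h\notin P_j(v)$ lie in $[0,\Lambda'\xi_j(v)]$. By~\eqref{e:hoeff}, the inequality
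\begin{equation}\label{e:low}
\sum_{h\notin P_j(v)}\beta_{jh}v_h\leq\psi_j(v)+\delta\xi_j(v)
\end{equation}
fails with probability at most $\exp(-2T^2)$. So we can fix, for each $j$, a sample for which $\psi_j(x)\leq2\eta$ and~\eqref{e:low} holds for all $v\in V$. Let $\psi=\frac1n\sum_j\psi_j$, and let $Z'$ consist of $Z$ and all the sampled coordinates. Then
\begin{equation}\label{e:psi}
\psi(z^{Z'})=\psi(x)+\delta\psi(\bar u)\leq3\eta.
\end{equation}

\emph{Step 2: random deletion of terms.} Let $\mu$ be any distribution on $V$. Call a pair $(j,h)$ \emph{popular} if $\mu\{v\colon h\in P_j(v)\}>\delta/(2R)$. For each $j$, the popular pairs have $m_j$-measure at most $2R/(\delta\Lambda')\leq\delta$. Therefore the form
\[
\chi(w)=\frac1n\sum_{(j,h)\text{ popular}}\beta_{jh}w_h
\]
satisfies $\chi(z)\leq\delta c(z)$.

Draw $v_1,\dots,v_R$ independently from $\mu$. Delete the term $(j,h)$ of $\xi_j$ if it is not popular and there is $i$ with $j\in J(v_i)$ and $h\in P_j(v_i)$. Each term is deleted with probability at most $\delta/2$. Let $\xi'_j$ be what remains of $\xi_j$, and put
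\[
\Phi=\frac1n\sum_j\xi'_j-(1-\delta)\rho.
\]
Always $\Phi\leq\bar\varphi+\delta\Gamma$. We claim that $\Phi\in K^*$ with high probability.

Let $w$ be an extreme ray of $K$. If $\rho(w)\leq0$, then $\Phi(w)\geq0$. Otherwise $\xi_j(w)\geq\rho(w)>0$ for all $j$. Define
\[
Y_i=\frac1n\sum_{j\in J(v_i)}\ \sum_{\substack{h\in P_j(v_i)\\(j,h)\text{ not popular}}}\frac{\beta_{jh}w_h}{\xi_j(w)}.
\]
These variables are independent, they lie in $[0,q/n]$, and $\E\sum_iY_i\leq\delta/2$. Moreover,
\[
\frac1n\sum_j\xi'_j(w)\geq\rho(w)\,\frac1n\sum_j\frac{\xi'_j(w)}{\xi_j(w)}\geq\rho(w)\Bigl(1-\sum_iY_i\Bigr).
\]
By~\eqref{e:chern}, $\Phi(w)<0$ has probability at most $\exp(-\delta n/(6q))=\exp(-T^2/6)$. There are at most $N$ extreme rays, which proves the claim.

Next, let $f_h(v)=\min(\hat h(v)/c(v),\Lambda)$. By~\eqref{e:hoeff}, for each $h$ the inequality
\begin{equation}\label{e:uniform}
\E_\mu f_h\leq\frac1R\sum_if_h(v_i)+\delta
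\end{equation}
fails with probability at most $\exp(-2T^2)$. Hence the event $\mathcal G$ that $\Phi\in K^*$ and~\eqref{e:uniform} holds for all $h$ has probability at least $1-\delta$.

\emph{Step 3: the value of $\Phi$ on the sample.} Let $v$ be one of the $v_i$. If $j\in J(v)$, then a surviving term of $\xi_j$ is either popular or outside $P_j(v)$. If $j\notin J(v)$, we use $\xi'_j(v)\leq\rho(v)+\varphi_j(v)$. As $0\leq\rho(v)\leq c(v)$, assumption (b) and~\eqref{e:low} give
\[
\Phi(v)\leq D(v),\qquad\text{where }D=(1+1/T)e+\psi+\chi+2\delta c.
\]
On $\mathcal G$, write $\Phi=\varphi_\pi$ with $\pi\geq0$. Then $\sum_h\pi_h=\Phi(x^+)\leq2$, and~\eqref{e:uniform} implies
\[
\sum_h\pi_h\,\E_\mu f_h\leq\frac1R\sum_i\frac{D(v_i)}{c(v_i)}+2\delta.
\]
Now replace $\pi$ by its expectation given $\mathcal G$. We obtain
\begin{equation}\label{e:average}
\E_\mu\Bigl[\sum_h\pi_hf_h-(1+2\delta)\frac Dc-2\delta\Bigr]\leq0.
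\end{equation}
Given $\mathcal G$, each term is deleted with probability at most $\delta$. Therefore
\begin{equation}\label{e:convex}
(1-\delta)\bar\varphi\leq\varphi_\pi\leq\bar\varphi+\delta\Gamma,\qquad\chi(z)\leq\delta c(z).
\end{equation}

\emph{Step 4: all the vectors at once.} The pairs $(\pi,\chi)$ of nonnegative coefficient vectors satisfying~\eqref{e:convex} form a compact convex set. The bracket in~\eqref{e:average} is affine in $(\pi,\chi)$, and for every $\mu$ we have found a pair satisfying~\eqref{e:average}. By the minimax theorem, a single pair satisfies~\eqref{e:convex} and
\[
\sum_h\pi_h\min\bigl(\hat h(v),\Lambda c(v)\bigr)\leq(1+2\delta)D(v)+2\delta c(v)\qquad\text{for all }v\in V.
\]
By~\eqref{e:convex} and~\eqref{e:Gamma}, $\sum_h\pi_h$ lies between $1-\delta$ and $1+T^{-6}$. Let $p'$ be the normalization of $\pi$, and put
\[
e'=(1+2/T)e+2\psi+2\chi+5\delta c.
\]
Then~\eqref{e:close} holds, and~\eqref{e:cost} follows from~\eqref{e:psi} and~\eqref{e:convex}. Also
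\[
\sum_hp'_h\min\bigl(\hat h(v),\Lambda c(v)\bigr)\leq e'(v).
\]
This gives the inequality required for $e'$-fineness when $e'(v)\leq c(v)$. When $e'(v)>c(v)$, that inequality follows from $\varphi_{p'}\leq c$.
\end{proof}

\subsection{Iteration and proof of Theorem~\ref{t:key}}

We first construct a fine distribution from $\varphi_0$. The numbers $t_i=F_i(x^+)$ have geometric mean at least $1$ and arithmetic mean at most $1+2s$. So the average of the nonnegative numbers $t_i-1-\ln t_i$ is at most $2s$. Since $t-1-\ln t\geq t/4$ for $t\geq4$, the form $\Delta_0=\frac1G\sum_{t_i>4}F_i$ satisfies $\Delta_0(x^+)\leq8s$. Let $p_0$ be the distribution which picks $j_i$ with probability proportional to $t_i$, among the indices with $t_i\leq4$. Then
\begin{equation}\label{e:start}
\varphi_0\leq(1+2s)\varphi_{p_0}+\Delta_0.
\end{equation}
Each index has probability at most $5/G$. By (iii), the support of any $v\in V$ has $p_0$-measure at most $5T/G\leq1/\Lambda$. Hence $p_0$ is $e_0$-fine for $e_0=\delta\Gamma$. Put $Z_0=\emptyset$.

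Consider the following process, with stages $t=0,\dots,T-1$. At stage $t$, draw $n$ groups of $r$ coordinates, all independently from $p_t$. Let $\varphi_{t,j}$ be the average of the forms $\hat h$ over the $j$th group, and let $\bar\varphi_t$ be the average of the $\varphi_{t,j}$. The stage \emph{succeeds} if these forms satisfy (a) and (b) with $e=e_t$. In that case Lemma~\ref{l:refine}, with choices fixed in advance, supplies $p_{t+1}$, $e_{t+1}$ and $Z_{t+1}$. Otherwise the process stops. At every stage which is reached,
\begin{equation}\label{e:budget}
|Z_t|\leq Tn\ell=T^{391},\qquad e_t(z^{Z_t})\leq\exp(2)\,(T^{-6}+7T\eta)\leq60\,T^{-2}.
\end{equation}

Call $h$ \emph{high} for $v$ at stage $t$ if $\hat h(v)>\Lambda e_t(v)$. By fineness, a coordinate drawn from $p_t$ is high for $v$ with probability at most $1/\Lambda$. If high values are replaced by zero, the expectation of $\hat h(v)$ is at most $e_t(v)$.

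\begin{lemma}\label{l:success}
With probability at least $3/4$, all the stages succeed.
\end{lemma}
\begin{proof}
Consider (b), for a fixed stage $t$ and a fixed $v$. Let $W_j$ be the value of $\varphi_{t,j}(v)$ with the high terms replaced by zero, and let $b=4ne_t(v)/q$. Let $J(v)$ consist of the groups which contain a high coordinate or have $W_j>b$. A group belongs to $J(v)$ with probability at most $r/\Lambda+q/(4n)\leq q/(2n)$. By~\eqref{e:chern}, $|J(v)|>q$ has probability at most $\exp(-q/6)$. By the same bound, $\sum_j\min(W_j,b)>(1+1/T)ne_t(v)$ has probability at most $\exp(-T^2/12)$. Summing over $t$ and $v$, we see that (b) ever fails with probability at most $1/8$.

If (a) fails, then some $\rho+\varphi_{t,j}$ is negative on an extreme ray, which must belong to $X$. So one of the events
\[
\mathcal E=\{\text{stage $t$ is reached and }\varphi_{t,j}(w)<1-\eta-\zeta(w)\},\qquad w\in X,
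\]
occurs. There are at most $TnN$ such events, so it is enough to show that each has probability less than $\exp(-2T)$.

Suppose that one of them does not, and let $\E'$ denote expectation given this event. Put $\omega=\E'\varphi_{t,j}$. Apply Lemma~\ref{l:cond} to all the samples of each stage $k<t$, and to the $j$th group of stage $t$. As $\sqrt{T/r}\leq T^{-5}$, it gives forms $\Delta'_k\in K^*$ with $\Delta'_k(x^+)\leq T^{-5}$ and
\[
\E'\varphi_{p_k}\leq\E'\bar\varphi_k+\Delta'_k\quad(k<t),\qquad\E'\varphi_{p_t}\leq\omega+\Delta'_t.
\]
Indeed, one takes $\Delta'_k=\E'\sum_h(p_h-p'_h)^+\hat h$ in the notation of that lemma. By~\eqref{e:close},
\[
\E'\bar\varphi_k\leq\E'\varphi_{p_{k+1}}+T^{-5}\,\E'\bar\varphi_k.
\]
Chaining these inequalities gives $\varphi_{p_0}\leq\omega+\Delta'$, with $\Delta'\in K^*$ and $\Delta'(x^+)\leq2T^{-4}=2s$. By~\eqref{e:start}, $\varphi_0\leq\omega+\Delta$ for some $\Delta\in K^*$ with $\Delta(x^+)\leq12s$.

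Now $\omega+\Delta\geq1$ on $X$ and $\omega(x^+)=1$. Lemma~\ref{l:expose} gives $\omega(w)\geq1-26s-\zeta(w)$. But $\omega(w)<1-\eta-\zeta(w)$ by the definition of $\mathcal E$, and $\eta>26s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:key}]
Before the draw of stage $t$, use Lemma~\ref{l:remove} to choose $d^t\in Q$ with $x\leq d^t\leq z^{Z_t}$, and write $d^t=\sum_v\alpha_vv$ with $\alpha_v\geq0$. By~\eqref{e:budget} and~\eqref{e:Gamma},
\[
e_t(d^t)\leq60\,T^{-2},\qquad\Gamma(d^t)\leq T^{14}.
\]
After the draw, split this sum as $d^t=a^t+b^t$. Here $a^t$ collects the vectors $v$ for which some coordinate drawn at stage $t$ is high, and $b^t$ collects the others.

Given the past, each $v$ goes into $a^t$ with probability at most $nr/\Lambda=1/T$. So for a fixed coordinate $h$, the event $a^t_h>d^t_h/2$ has conditional probability at most $2/T$. It follows that
\begin{equation}\label{e:rare}
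\Prob\bigl(\text{for some $h$, we have $a^t_h>d^t_h/2$ at all $T$ stages}\bigr)\leq N(2/T)^T<1/2.
\end{equation}

We now bound the same probability from below. In the expectations which follow, a quantity attached to a stage which is not reached counts as zero. No sampled coordinate is high for a vector occurring in $b^t$, so $\E\bar\varphi_t(b^t)\leq60\,T^{-2}$. For $k\geq t$, the conditional expectation of $\bar\varphi_{k+1}$ given the earlier stages is $\varphi_{p_{k+1}}$. Thus~\eqref{e:close} gives
\[
\E\bar\varphi_{k+1}(b^t)\leq(1+2\delta)\,\E\bar\varphi_k(b^t)+2T^{-6}.
\]
Hence $\E\bar\varphi_{T-1}(b^t)\leq130\,T^{-2}$ for each $t$. By Markov's inequality and Lemma~\ref{l:success}, with probability at least $1/2$ all the stages succeed and
\[
\bar\varphi_{T-1}\Bigl(\sum_tb^t\Bigr)\leq\frac14.
\]
In that case, (a) evaluated at $x$ gives $\bar\varphi_{T-1}(x)\geq1-\eta$. So some coordinate $h$ drawn at the last stage has $\sum_tb^t_h<x_h/2$. Since $d^t\geq x$, this coordinate satisfies $a^t_h>d^t_h/2$ for every $t$. This contradicts~\eqref{e:rare}.
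\end{proof}

\section{Short minors and the enumeration algorithm}\label{s:algo}

\subsection{Producing essential vectors}

Let $V=(v_1,v_2,\dots)$. Call $C\subseteq V$ \emph{short} if, for some $t\geq0$ and some set $\Theta$ of at most $T^{406}$ coordinates, $C$ is the set
\[
\{v_i\colon i\leq t,\ v_i\text{ vanishes on }\Theta\},
\]
possibly together with $v_{t+1}$. A short set can be large, but few indices specify it.

\begin{lemma}\label{l:scan}
Let $(K,V)$ be an incomplete instance of size at most $N$. There is a short set whose contraction is incomplete and either is evident, or has a nonempty family $H$ of essential vectors such that each coordinate is positive on at most $T^{-405}|H|$ of them.
\end{lemma}
\begin{proof}
Start with $C=\emptyset$ and scan $V$ in order. Add the current vector to $C$ if the contraction stays incomplete. Otherwise call the vector a \emph{hole}. At any time the contraction of $C$ is incomplete. By Lemma~\ref{l:minor}, contracting $C$ together with any hole gives a complete instance. In particular the holes have nonzero projections. By Lemma~\ref{l:essential}, these projections are essential unless the contraction of $C$ is evident.

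Say that the holes are \emph{covered} if some set $\Theta$ of at most $T^{406}$ coordinates outside $\supp C$ meets the support of every hole. If this is so after $t$ steps, then $C$ consists exactly of the $v_i$ with $i\leq t$ which vanish on $\Theta$. Stop as soon as the holes are not covered, or at the end of the list. In both cases $C$ is short. Assume that its contraction is not evident.

Suppose first that the scan ends with the holes covered. Then the contracted list is nonempty and all its members are essential. In the contracted instance, take $y\in Q^*\setminus K^*$. Subtract from it the largest multiple of the sum of the coordinates which keeps it in $Q^*$. The resulting form vanishes at a member of the list and does not belong to $K^*$, a contradiction.

So the holes are not covered. As long as some coordinate of the contraction is positive on more than a fraction $T^{-405}$ of the remaining holes, discard those holes. This cannot exhaust the holes, since it would do so within $T^{406}$ steps and cover them. The projections of the remaining holes form $H$.
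\end{proof}

\subsection{Halving the number of zeros}

\begin{lemma}\label{l:halve}
Let $(K,V)$ be an incomplete instance of size at most $N$ with a family $H$ as in Lemma~\ref{l:scan}. There is $U\subseteq V$ with $|U|\leq T^{403}$ such that the restriction to $\supp U$ is incomplete and has $\zer\leq\frac12\zer(K,V)$.
\end{lemma}
\begin{proof}
Let $S$ be the support of a missing ray with the smallest number of nonzero coordinates, and let $k=|E\setminus S|=\zer(K,V)$. A greedy choice gives a set $\Theta\subseteq E\setminus S$ of at most $T^{404}$ coordinates meeting the support of each $v\in V$ with $|\supp v\setminus S|>T^{-403}k$. Restrict to $E\setminus\Theta$. The instance stays incomplete, and now every vector of the list satisfies
\begin{equation}\label{e:light}
|\supp v\setminus S|\leq T^{-403}k.
\end{equation}

At most a fraction $1/T$ of $H$ has been lost. Draw $u_1,\dots,u_G$ uniformly and independently from the rest of $H$, where $G=T^{400}$. A given coordinate is positive on more than $T$ of them with probability at most $(2GT^{-405})^T<1/N$. So we can fix $u_1,\dots,u_G$ satisfying condition (ii) of Theorem~\ref{t:key}.

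Start with $U=\{u_1,\dots,u_G\}$. Choose a missing ray $w$ of the restricted instance for which $S'=\supp w\setminus\supp U$ has the least cardinality. Suppose that $S'\neq\emptyset$, and consider the further restriction to $S'\cup\supp U$. It is incomplete, and the $u_i$ are essential in it by Lemma~\ref{l:essential}. The $u_i$ vanish on $S'$. By minimality, all the missing rays of this restriction are positive on the whole of $S'$, so every coordinate in $S'$ is essential.

We claim that some vector of its list is positive on more than $T^{-401}|S'|$ coordinates of $S'$. If not, draw $j_1,\dots,j_G$ uniformly and independently from $S'$. A given vector is positive on more than $T$ of them with probability at most $T^{-T}<1/N$. So some draw satisfies (iii), contrary to Theorem~\ref{t:key}.

Add such a vector to $U$ and repeat. Each step multiplies the minimum of $|S'|$ by at most $1-T^{-401}$. After at most $T^{402}$ steps we have $S'=\emptyset$, and the restriction to $\supp U$ is incomplete. Moreover $|U|\leq T^{403}/2$, so~\eqref{e:light} gives $|\supp U|\leq|S|+k/2$. Every missing ray of this restriction is a missing ray of $(K,V)$, and so it has at least $|S|$ nonzero coordinates.
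\end{proof}

\begin{theorem}\label{t:short}
For every instance with $|E|,|V|\leq N$, one can list in time $2^{O(T^{408})}$ a family of minors with the following property. If the instance is incomplete and $K$ has at most $N$ extreme rays, then one of these minors is evident.
\end{theorem}
\begin{proof}
A \emph{round} consists of the contraction of a short set, followed by the restriction to the support of at most $T^{403}$ vectors of the list. Take all the minors met in the course of at most $T+1$ rounds, including those met in the middle of a round. Each is specified by $O(T^{407})$ integers between $0$ and $N$, and it is computed from the supports of the vectors of $V$.

By Lemmas~\ref{l:minor}, \ref{l:scan} and~\ref{l:halve}, in an incomplete instance of size at most $N$ some round either meets an evident minor, or ends in an incomplete instance with $\zer$ at least halved. Initially $\zer\leq2^T$. So after $T+1$ rounds of the second kind we have $\zer=0$, and Lemma~\ref{l:evident} applies.
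\end{proof}

\subsection{Listing rays, vertices and facets}

\begin{theorem}\label{t:main}
Let $A$ and $B$ be rational matrices with $m$ columns and total encoding length $\mathcal L$. Suppose that $m$ and the number of extreme rays of $\{x\geq0\colon Ax=Bx\}$ are at most $N$, where $N\geq2$.
\begin{itemize}
\item[1.] Given $A$, $B$ and $N$, a deterministic algorithm lists all the extreme rays and halts within $2^{O((\log N)^{408})}\mathcal L^{O(1)}$ bit operations.
\item[2.] Given only $A$ and $B$, a deterministic algorithm prints extreme rays without repetition, and has printed all of them within the same bound.
\end{itemize}
\end{theorem}
\begin{proof}
1: Start with the empty list. Test all the minors of Theorem~\ref{t:short} by Lemma~\ref{l:evident}. If a missing ray is found, add it to the list and start again. Otherwise the list is complete. There are at most $N+1$ passes. Extreme rays have primitive integer representatives of length polynomial in $\mathcal L$. By Lemma~\ref{l:minor}, each minor is obtained directly from $A$, $B$ and the list by one restriction and one projection. So each test takes time polynomial in $\mathcal L$ and $N$.

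2: Run the first algorithm with the trial bounds $m,2m,4m,\dots$, keeping the list from one run to the next. Abandon a run when the length of the list exceeds its bound. The first run whose bound is valid completes the list, and that bound is at most $2N$.
\end{proof}

\begin{corollary}
The conclusions of Theorem~\ref{t:main} hold for listing
\begin{itemize}
\item[1.] the vertices and the extreme directions of a pointed rational polyhedron, where $N$ bounds their total number and the number of inequalities;
\item[2.] the facets of the convex hull of rational points, where $N$ bounds the number of points and the number of facets;
\item[3.] the extreme nonnegative eigenvectors of a rational pencil $Ax=\lambda Bx$ for a given rational $\lambda$, where $N$ bounds their number and the number of columns.
\end{itemize}
\end{corollary}
\begin{proof}
In the first case, the slacks embed the homogenization of the polyhedron as the nonnegative part of a rational subspace. In the second, use the cone of the nonnegative vectors of values taken by affine functions on the given points. The third case is~\eqref{e:system} with $\lambda B$ in place of $B$.
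\end{proof}

\begin{corollary}\label{c:verif}
Let $P$ be a rational polytope given by fewer than $N$ inequalities, and let $V$ be a list of at most $N$ rational points of $P$. In time $2^{O((\log N)^{408})}$ times a polynomial in the input size, one can either prove that $P\neq\conv V$, or certify the following alternative: $P=\conv V$, or else $P$ has more than $N$ vertices and $\conv V$ has more than $N$ facets.
\end{corollary}
\begin{proof}
First check that $P$ and $V$ have the same affine hull. After homogenization, apply Theorem~\ref{t:short} and Lemma~\ref{l:evident} to $(K,V)$. Apply them also to the dual instance, whose cone is $Q^*$, whose coordinates are the evaluations at the points of $V$, and whose list consists of the inequalities of $K$. Each instance is complete if and only if $Q=K$, and the extreme rays of $Q^*$ are the facets of $Q$.
\end{proof}

\section{Conclusions}

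We have shown that a polytope with few vertices and few facets cannot hide any of its vertices from a search of quasi-polynomial size. Any incomplete list is exposed by a minor with a polylogarithmic description. In particular, deciding completeness under a polynomial bound on the true number of vertices cannot be NP-hard, unless all of NP has quasi-polynomial algorithms.

The main question left is that of a stopping rule. Theorem~\ref{t:key} is the only place in the proof of Theorem~\ref{t:short} where the bound on the number of extreme rays is needed. It enters there through Lemma~\ref{l:expose}, Step~2 of Lemma~\ref{l:refine}, and Lemma~\ref{l:success}. A version of Theorem~\ref{t:key} without this bound would give an unconditional quasi-polynomial completeness test. By Corollary~\ref{c:verif}, a hard family for that test must have both very many missing vertices and very many missing facets. It also remains to find the right exponent.

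\end{document}
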